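\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\uX}{\underline{X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bC}{{\bf C}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}

\begin{document}

\title{Zariski openness of the constant scalar curvature condition via a partition function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $\uX\rightarrow S$ is a smooth projective morphism to a quasi-projective complex variety, with connected fibres $X_{s}$ of dimension $n\geq 1$. When the fibres are Fano, write $S^{*}$ for the set of $s$ such that $X_{s}$ carries a K\"ahler-Einstein metric.

\begin{thm} If every fibre is a Fano manifold with finitely many automorphisms, then $S^{*}$ is open in the Zariski topology.
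\end{thm}

This is due to Odaka \cite{Od}, who deduced it from the existence theorem of Chen, Donaldson and Sun. It also follows from that existence theorem together with the openness of uniform K-stability for Fano varieties, proved by Blum and Liu \cite{BL}. Donaldson \cite{D} found a proof which needs no existence theorem and applies to other polarisations. To state his result, let $L\rightarrow\uX$ be an algebraic line bundle which is ample on the fibres. From now on $S^{*}$ is the set of $s$ for which $c_{1}(L_{s})$ contains a constant scalar curvature K\"ahler (cscK) metric.

\begin{defn} We say that Property R holds if the cscK metrics on the fibres over $S^{*}$ have uniformly bounded diameter and uniformly bounded Ricci curvature.
\end{defn}

\begin{thm} If Property R holds and all the groups $\Aut(X_{s},L_{s})$ are finite, then $S^{*}$ is open in the Zariski topology.
\end{thm}

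Here $\Aut(X_{s},L_{s})$ is the subgroup of $\Aut(X_{s})$ fixing the isomorphism class of $L_{s}$. Theorem 1 is the anticanonical case, in which Myers' theorem supplies Property R.

The purpose of this article is to give a simpler proof of Theorem 2. The proof in \cite{D} rests on the structure theory of Gromov-Hausdorff limits \cite{DS}, a volume estimate for the region of large curvature, a localised Bergman expansion, and a study of Futaki invariants of degenerations, which in turn uses the Arezzo-Pacard gluing theorem and asymptotic Chow stability. We use none of these. In their place we show that coercivity of the Mabuchi functional spreads from one very general fibre to a Zariski-open set, because it is governed by the convergence of a single integral with algebraic singularities. Our main input about cscK metrics concerns one manifold at a time: it is the theorem of Berman, Darvas and Lu \cite{BDL} that existence implies coercivity.

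Property R enters only in a short a priori estimate at the end. If one is willing to quote the existence theorem of Chen and Cheng \cite{CC} instead of that estimate, the hypothesis disappears.

\begin{thm} If all the groups $\Aut(X_{s},L_{s})$ are finite, then $S^{*}$ is open in the Zariski topology.
\end{thm}

The proof of Theorem 2 does not use \cite{CC}. As far as I know Theorem 3 is new. Dervan \cite{De} proved that $S^{*}$ is a countable intersection of Zariski-open sets, using Trusiani's work on the Yau-Tian-Donaldson conjecture, and recorded Zariski openness as a conjecture. For surfaces, Zhang and Zhou \cite{ZZ} replaced Property R by a bound on Sobolev constants.

Section 2 deduces the theorems from four propositions, which are proved in Sections 3 to 5. Several of the ideas are borrowed. The plan of approximating a stability threshold by algebraic data at one finite level, uniformly in a family, is that of \cite{BL}. Smoothing the entropy by an Aubin-Yau equation is the device of Darvas and Zhang \cite{DZ}. The partition function was introduced by Berman \cite{B1}, and our use of H\"older's inequality to estimate it is modelled on \cite{B2}. The comparisons between energy and determinants are those used by K. Zhang \cite{KZ}. What is added here is the two-sided comparison of the resulting functional with the Mabuchi functional (Propositions 1 and 3) and the argument which spreads a bound for it over the base (Proposition 2).

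\section{Proof of Theorem 2}

\subsection{Energy functionals}

As in \cite{D}, we first reduce to a generic statement.

\begin{lem} For Theorems 2 and 3 it is enough to show that, when $S$ is smooth and irreducible and $S^{*}\neq\emptyset$, the set $S^{*}$ contains a non-empty Zariski-open set.
\end{lem}

Indeed, let $Y$ be an irreducible component of the Zariski closure of $S\setminus S^{*}$, so that $Y\setminus S^{*}$ is Zariski-dense in $Y$. If $Y$ met $S^{*}$ then the statement, applied over a resolution of $Y$, would contradict this density. So $S\setminus S^{*}$ equals its closure.

Assume then that $S$ is smooth and irreducible and $S^{*}\neq\emptyset$. Since the groups $\Aut(X_{s},L_{s})$ are finite, the implicit function theorem shows that $S^{*}$ is open in the classical topology \cite{FS}. By Baire's theorem it meets every countable intersection of non-empty Zariski-open sets. In particular we are free to shrink $S$.

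Let $K$ be the relative canonical bundle. Choose $a\geq 1$ so that $L_{\pm}=L^{a}\otimes K^{\pm1}$ are very ample on the fibres, and shrink $S$ so that their spaces of sections have algebraic frames. The frames give Fubini-Study metrics on $L_{\pm}$, with fibrewise curvature forms $\omega_{\pm}$. These induce metrics on $L$ and $K$, with curvature forms
$$\omega=\frac{\omega_{+}+\omega_{-}}{2a},\qquad \chi=\frac{\omega_{+}-\omega_{-}}{2}.$$
The point of this choice is that $-a\omega\leq\chi\leq a\omega$ on every fibre, with the same $a$. The metric on $K$ gives a volume form $\nu$ on each fibre, which we scale to have mass $1$.

We work on a fibre $X$ and usually omit $s$. Put $dd^{c}=\frac{i}{2\pi}\partial\overline{\partial}$ and $V=\int\omega^{n}$. A {\it potential} is a smooth function $u$ with $\omega_{u}=\omega+dd^{c}u>0$. It is {\it normalised} if $\sup u=0$. Write $\mu_{u}=\omega_{u}^{n}/V$ and
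$$E(u)=\frac{1}{(n+1)V}\sum_{j=0}^{n}\int u\,\omega_{u}^{j}\wedge\omega^{n-j},\qquad
E_{\chi}(u)=\frac{1}{V}\sum_{j=0}^{n-1}\int u\,\chi\wedge\omega_{u}^{j}\wedge\omega^{n-1-j}.$$
The Mabuchi functional is $M=H+P$, where
$$H(u)=\int\log\frac{\mu_{u}}{\nu}\,\mu_{u},\qquad P=E_{\chi}+\kappa E,\qquad \kappa=-\frac{n}{V}\int\chi\wedge\omega^{n-1}.$$
Both $H$ and $P$ are unchanged by adding a constant to $u$. The difference $E(v)-E(u)$ is the mean of the $n+1$ integrals $V^{-1}\int(v-u)\,\omega_{u}^{j}\wedge\omega_{v}^{n-j}$, which increase with $j$, and there is a similar formula for $E_{\chi}$. Thus $E$ is monotone and
\begin{equation}\label{conc}
\int(v-u)\mu_{v}\leq E(v)-E(u)\leq\int(v-u)\mu_{u},
\end{equation}
\begin{equation}\label{ord}
\int(v-u)\mu_{u}\leq(n+1)(E(v)-E(u))\qquad\mbox{if } u\leq v.
\end{equation}
Jensen's inequality gives $H\geq0$ and, for every continuous $\phi$,
\begin{equation}\label{jen}
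\int\phi\,\mu_{u}\leq H(u)+\log\int e^{\phi}\nu.
\end{equation}

We quote two facts. First, a cscK potential minimises $M$ \cite{BB}. Second, if $c_{1}(L)$ contains a cscK metric and $\Aut(X,L)$ is finite, then for some $\delta>0$ and $C$
\begin{equation}\label{bdl}
M(u)\geq4\delta|E(u)|-C\qquad\mbox{for all normalised } u.
\end{equation}
This is Theorem 1.5 of \cite{BDL}. The statement there involves the infimum of Aubin's functional $J$ over an orbit of $\Aut_{0}(X)$. In our case that group is compact, so the infimum is $|E(u)|+O(1)$.

\subsection{The partition function}

Put $k_{0}=(2n+1)a$. We use a real parameter $\beta\geq1$ and a large integer $k>\max(\beta,k_{0})$, and set
$$p=\beta/k,\qquad\theta=1-k_{0}/k.$$
Let $S_{k}\subset S$ be a non-empty Zariski-open set over which $L^{k}$ is fibrewise very ample and the spaces $H^{0}(X_{s},L^{k})$ have an algebraic frame $\sigma=(\sigma_{1},\dots,\sigma_{N})^{T}$. We will shrink $S_{k}$ once more, in Lemma 6.

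{\bf Convention.} Constants written $C$ or $O(1)$ may depend on the numerical parameters, such as $\beta$ and $k$, but never on a potential or a matrix. They may depend on $s$, but they are {\it locally bounded in $s$}, in the classical topology, on the set under discussion.

Each $g\in GL(N,\bC)$ defines a potential $u_{g}=k^{-1}\log|g\sigma|^{2}$. Let $\|g\|$ be the Hilbert-Schmidt norm. Homogeneity and compactness of the unit sphere of matrices give
\begin{equation}\label{sup}
\sup u_{g}=k^{-1}\log\|g\|^{2}+O(1),\qquad\log\int e^{\beta u_{g}}\nu=\beta\sup u_{g}+O(1).
\end{equation}
On $X^{N}$ we have the function $D=|\det(\sigma_{i}(x_{j}))|^{2}$. For a potential $v$ define
$$Z(v)=\int_{X^{N}}D^{p}\prod_{j=1}^{N}e^{-\beta\theta^{2}v(x_{j})}\,\nu^{\otimes N},\qquad
F(v)=-\frac{1}{N}\log Z(v)-\beta E(v)+P(v).$$
The first two terms of $F$ are a substitute for the entropy $H$, and the factor $\theta^{2}$ merely makes room for some positivity. If $\sup|v-v'|\leq C$ then $E$, $P$ and $F$ differ at $v$ and $v'$ by $O(1)$.

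\begin{defn} Fix $\beta$ and $k$. A subset of $S_{k}$ satisfies Condition $(\epsilon,\delta)$ if, on the fibres over it,
\begin{enumerate}
\item[(a)] $E(u_{h})\geq-\epsilon\sup u_{h}-C$ for all $h\in SL(N,\bC)$;
\item[(b)] $F(u_{g})\geq-\delta E(u_{g})-C$ for all $g\in GL(N,\bC)$ with $\|g\|=1$.
\end{enumerate}
\end{defn}

\subsection{The main argument}

Fix $0<\delta\leq1/4$. The first proposition turns coercivity into the finite-dimensional condition, the second moves that condition to other fibres, and the third turns it back into coercivity.

\begin{prop} Suppose that $s_{0}$ lies in all the $S_{k}$ and that (\ref{bdl}) holds on $X_{s_{0}}$. Then there is a $\beta$ such that, for any $\epsilon>0$ and all large enough $k$, the point $s_{0}$ satisfies Condition $(\epsilon,3\delta)$.
\end{prop}

\begin{prop} There is a countable collection of non-empty Zariski-open subsets of $S$, including the $S_{k}$ and independent of $\beta,\epsilon,\delta$, with the following property. If $s_{0}$ lies in all of them and satisfies Condition $(\epsilon,3\delta)$ for some $\beta,k$, then a Zariski-open neighbourhood of $s_{0}$ satisfies Condition $(\epsilon,2\delta)$ for the same $\beta,k$.
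\end{prop}

\begin{prop} Given $\beta$, put $\epsilon=\delta/(2\beta)$. For all large enough $k$, if any set $U\subset S_{k}$ satisfies Condition $(\epsilon,2\delta)$ then, on the fibres over $U$,
\begin{equation}\label{coer}
M(u)\geq\delta|E(u)|-C\qquad\mbox{for all normalised } u.
\end{equation}
\end{prop}

\begin{prop} If Property R holds and (\ref{coer}) holds over an open set $U$, then $S^{*}\cap U$ is closed in $U$ in the classical topology.
\end{prop}

To prove Theorem 2, choose $s_{0}\in S^{*}$ lying in all the sets of Proposition 2. Then (\ref{bdl}) holds on $X_{s_{0}}$ for some $\delta\leq1/4$. Take $\beta$ from Proposition 1, put $\epsilon=\delta/(2\beta)$, and take $k$ large enough for Propositions 1 and 3. We obtain a Zariski-open neighbourhood $U$ of $s_{0}$ over which (\ref{coer}) holds. In the classical topology $U$ is connected, and $S^{*}\cap U$ is non-empty, open and, by Proposition 4, closed. So $U\subset S^{*}$, and Lemma 1 finishes the proof.

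For Theorem 3, omit Proposition 4. The theorem of Chen and Cheng \cite{CC} says that a K\"ahler class on which (\ref{coer}) holds contains a cscK metric, so again $U\subset S^{*}$.

\section{Proof of Propositions 1 and 3}

\subsection{Three standard estimates}

The lemmas in this subsection are known in substance. We give proofs because the dependence of the constants matters. The first is an integration by parts of the kind used in \cite{BBGZ}.

\begin{lem} There is a number $A$, depending only on $n,a,\kappa$, such that for potentials $u\leq v\leq0$
$$|P(v)-P(u)|\leq A\sqrt{(E(v)-E(u))\,|E(u)|}.$$
\end{lem}

Put $f=v-u\geq0$, $d=E(v)-E(u)$, $u_{t}=u+tf$ and $\omega_{t}=\omega_{u_{t}}$. Since $\pm\chi\leq a\omega$,
$$|P(v)-P(u)|\leq|\kappa|d+\frac{na}{V}\int_{0}^{1}\!\!\int f\,\omega\wedge\omega_{t}^{n-1}\,dt .$$
Writing $\omega=\omega_{t}-dd^{c}u_{t}$ and integrating by parts, the right side becomes
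$$(|\kappa|+na)d+\frac{na}{V}\int_{0}^{1}\!\!\int df\wedge d^{c}u_{t}\wedge\omega_{t}^{n-1}\,dt .$$
By (\ref{ord}) we have
$$\frac{n}{V}\int_{0}^{1}\!\!\int df\wedge d^{c}f\wedge\omega_{t}^{n-1}\,dt=\int f(\mu_{u}-\mu_{v})\leq(n+1)d,$$
$$\frac{1}{V}\int du_{t}\wedge d^{c}u_{t}\wedge\omega_{t}^{n-1}\leq\int(-u_{t})\mu_{u_{t}}\leq(n+1)|E(u)|.$$
The lemma follows from the Cauchy-Schwarz inequality and $d\leq|E(u)|$.

Taking $v=0$ gives $|P(u)|\leq A|E(u)|$ for $u\leq0$. Next, suppose that $u$ is normalised, $u-C\leq v\leq C$ and $\eta>0$. Applying the lemma to $u-2C$ and $v-C$ gives
\begin{equation}\label{close}
E(v)-E(u)\leq\eta^{2}|E(u)|+C\ \Longrightarrow\ |P(v)-P(u)|\leq A\eta|E(u)|+O(1).
\end{equation}

For a potential $u$, give $H^{0}(X,L^{k})$ the norm $\|\tau\|_{u}^{2}=\int|\tau|^{2}e^{-k\theta u}\nu$. This is the natural $L^{2}$ norm on holomorphic $n$-forms with values in $L^{k}\otimes K^{-1}$, for a metric on that bundle with curvature
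\begin{equation}\label{curv}
k\theta\,\omega_{u}+k_{0}\omega-\chi=k\theta\,\omega_{u}+n\omega_{+}+(n+1)\omega_{-}.
\end{equation}
The next lemma is Demailly's approximation \cite{Dem}.

\begin{lem} Let $u$ be normalised, let $(b_{i})$ be an orthonormal basis for $\|\ \|_{u}$ and put $v=k^{-1}\log\sum|b_{i}|^{2}$. Then $u-C\leq v\leq C$ and $\int e^{k(v-\theta u)}\nu=N$.
\end{lem}

The integral formula is the definition, and $v\leq C$ because $\|\ \|_{u}\geq\|\ \|_{0}$. Fix $x\in X$. On a coordinate ball of fixed size about $x$, the Ohsawa-Takegoshi theorem gives a holomorphic section of $L^{k}$ with pointwise norm $1$ at $x$ and squared weighted norm at most $Ce^{-k\theta u(x)}$. Let $\psi=n\log\sum|\tau_{j}|^{2}$, where the $\tau_{j}$ are a basis of the sections of $L_{+}$ vanishing at $x$, orthonormal with respect to the chosen frame. Then $\psi\leq0$, $dd^{c}\psi\geq-n\omega_{+}$ and $\psi=2n\log{\rm dist}(\cdot,x)+O(1)$. By (\ref{curv}), the curvature is at least $\omega_{-}$ even with the extra weight $e^{-\psi}$. Cut off the local section and correct it by H\"ormander's estimate with this weight. The correction vanishes at $x$, so we get a global section $\tau$ with $|\tau(x)|=1$ and $\|\tau\|_{u}^{2}\leq Ce^{-k\theta u(x)}$. Hence $v\geq\theta u-C\geq u-C$.

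Let $G(u)$ be the Gram matrix of $\sigma$ for $\|\ \|_{u}$. The following two inequalities are in Section 4 of \cite{KZ}, and go back to \cite{BF} and \cite{BBGZ} respectively. We need them on one fibre only.

\begin{lem} On a fixed fibre there is a sequence $\epsilon_{k}\rightarrow0$ such that
\begin{enumerate}
\item[(i)] $\log\det G(w)\leq-(1+\epsilon_{k})kNE(w)+C$ for all potentials $w\leq0$;
\item[(ii)] $E(u_{h})\geq-\epsilon_{k}\sup u_{h}-C$ for all $h\in SL(N,\bC)$.
\end{enumerate}
\end{lem}

Let $\rho=\sum|b_{i}|^{2}$ for a basis orthonormal for $\|\ \|_{0}$, and put $\phi_{0}=k^{-1}\log\rho$. The leading term of the Bergman expansion for a fixed smooth metric (\cite{MM}, Section 4.1) says that $\rho\nu/(N\mu_{0})\rightarrow1$ in $C^{2}$. So for some positive $\epsilon_{k}\rightarrow0$,
$$\rho\nu\leq(1+\epsilon_{k})N\mu_{0},\qquad N\mu_{\phi_{0}}\leq(1+\epsilon_{k})\rho\nu.$$
Call a smooth path of potentials $w_{t}$ a {\it subgeodesic} if $\ddot{w}_{t}\geq|\partial\dot{w}_{t}|^{2}_{\omega_{w_{t}}}$, that is, if $w_{{\rm Re}\,z}$ is $\omega$-plurisubharmonic on the product of $X$ with a strip. The second derivative of $E(w_{t})$ is $\int(\ddot{w}_{t}-|\partial\dot{w}_{t}|^{2})\mu_{w_{t}}$, so $E$ is convex along subgeodesics. So is $-\log\det G$, by (\ref{curv}) and Berndtsson's theorem \cite{Bn} that a semipositively curved family of metrics induces a semipositively curved $L^{2}$ metric on holomorphic $n$-forms.

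For (i), Chen's approximate geodesics \cite{Ch} provide a smooth path $w_{t}$, $0\leq t\leq1$, from $0$ to $w$ with $(\ddot{w}_{t}-|\partial\dot{w}_{t}|^{2})\mu_{w_{t}}=c\mu_{0}$ for some $c\in(0,1]$. Then $\dot{w}_{0}\leq w\leq0$ and $\int\dot{w}_{0}\mu_{0}=E(w)-c/2$. By convexity,
$$\log\det G(0)-\log\det G(w)\geq k\theta\int\dot{w}_{0}\,\rho\nu\geq(1+\epsilon_{k})kN(E(w)-1).$$

For (ii), up to a constant independent of $h$ we can write $u_{h}=k^{-1}\log\sum e^{\lambda_{i}}|b_{i}|^{2}$, with $(b_{i})$ orthonormal for $\|\ \|_{0}$ and $\sum\lambda_{i}=0$. Put $\lambda=\max\lambda_{i}$, so that $\sup u_{h}=\lambda/k+O(1)$. The path $\phi_{t}=k^{-1}\log\sum e^{t(\lambda_{i}-\lambda)}|b_{i}|^{2}$ is a subgeodesic with $\dot{\phi}_{0}\leq0$. Thus
$$E(u_{h})-\frac{\lambda}{k}-E(\phi_{0})\geq\int\dot{\phi}_{0}\,\mu_{\phi_{0}}\geq\frac{1+\epsilon_{k}}{N}\int\dot{\phi}_{0}\,\rho\nu=-(1+\epsilon_{k})\frac{\lambda}{k},$$
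which is (ii).

\subsection{Proof of Proposition 1}

Part (a) of the condition follows from Lemma 4(ii), since $\sup u_{h}\geq-C$ on $SL(N,\bC)$. For (b) it is enough, by (\ref{sup}), to show that $F(v)\geq3\delta T-C$ for every normalised potential $v$, where $T=|E(v)|$. Choose $\eta>0$ with $A\eta+\eta^{2}\leq\delta/2$ and put $\beta=(A+2)/\eta^{2}$. Below, $o(1)$ denotes a number independent of $v$ which tends to $0$ as $k\rightarrow\infty$.

Put $\gamma=\beta\theta/(1-p)=\beta+o(1)$. By the theorem of Aubin and Yau \cite{Y} there is a potential $w$ with
$$\mu_{w}=e^{\gamma(w-\theta v)}\nu.$$
At a maximum of $w$ we have $\omega_{w}\leq\omega$, and at a minimum of $w-\theta v$ we have $\omega_{w}\geq(1-\theta)\omega$. It follows that $v-C\leq\theta v-C\leq w\leq C$. So $d=E(w)-E(v)$ lies between $-C$ and $T+C$. By (\ref{conc}),
\begin{equation}\label{ent}
H(w)=\gamma\int(w-\theta v)\mu_{w}\leq\gamma\int(w-v)\mu_{w}\leq\gamma d\leq\beta d+o(1)T+C.
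\end{equation}

The integrand of $Z(v)$ factors as
$$\Big(D\prod_{j}e^{-k\theta w(x_{j})}\Big)^{p}\Big(\prod_{j}e^{\gamma(w-\theta v)(x_{j})}\Big)^{1-p}.$$
Expanding the determinants shows that the first bracket has integral $N!\det G(w)$, and the second has integral $1$. H\"older's inequality and Lemma 4(i), applied to $w-C$, give
$$-\frac{1}{N}\log Z(v)\geq\beta(1+\epsilon_{k})E(w)-C\geq\beta E(w)-o(1)T-C.$$
Therefore
$$F(v)\geq\beta d+P(v)-o(1)T-C.$$

If $d\geq\eta^{2}T$ then $\beta d+P(v)\geq2T$, which is more than we need. Otherwise (\ref{close}) applies to $v$ and $w$, and with (\ref{ent}) it gives
$$F(v)\geq M(w)-(A\eta+o(1))T-C.$$
In this case $-E(w)\geq(1-\eta^{2})T$. Since $\sup w=O(1)$, the hypothesis (\ref{bdl}) gives $M(w)\geq(4\delta-\eta^{2})T-C$. By the choice of $\eta$ we conclude that $F(v)\geq3\delta T-C$ once $k$ is large.

\subsection{Proof of Proposition 3}

We need a lower bound for $Z$. It comes from choosing a balanced basis, in the manner of \cite{D2}.

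\begin{lem} For each potential $v$ there is an $h\in SL(N,\bC)$ with
$$\frac{1}{N}\log Z(v)\geq\log\int e^{\beta(u_{h}-\theta^{2}v)}\nu-1.$$
\end{lem}

By (\ref{sup}) the integral on the right is a proper function of $h$. Take a minimiser, and write $\tau=h\sigma$ and $\Omega=e^{\beta(u_{h}-\theta^{2}v)}\nu$. Differentiating along $e^{tB}h$, for trace-free Hermitian $B$, shows that the matrix
$$\int\frac{\tau_{i}\overline{\tau}_{j}}{|\tau|^{2}}\,\Omega$$
is scalar. Its trace is $\Omega(X)$, so it is $\Omega(X)/N$ times the identity. Put $\Theta=D/\prod_{j}|\tau(x_{j})|^{2}$. Since $\det h=1$ we have $D=|\det(\tau_{i}(x_{j}))|^{2}$, and Hadamard's inequality gives $\Theta\leq1$. As $p<1$,
$$Z(v)=\int\Theta^{p}\,\Omega^{\otimes N}\geq\int\Theta\,\Omega^{\otimes N}=N!\Big(\frac{\Omega(X)}{N}\Big)^{N}\geq\Big(\frac{\Omega(X)}{e}\Big)^{N}.$$
This proves the lemma.

Now let $u$ be a normalised potential on a fibre over $U$, and put $T=|E(u)|$. If $H(u)\geq(A+1)T$ then $M(u)\geq T$, so assume that $H(u)\leq(A+1)T$. Put
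$$\eta^{2}=\frac{A+1+(n+1)k_{0}}{k},$$
a number independent of $s$. Let $v$ be the potential given by Lemma 3. By (\ref{ord}) we have $\int(-u)\mu_{u}\leq(n+1)T$. Using (\ref{conc}), and then (\ref{jen}) with $\phi=k(v-\theta u)$, we get
\begin{equation}\label{near}
E(v)-E(u)\leq\int(v-u)\mu_{u}\leq\frac{H(u)+\log N}{k}+\frac{k_{0}}{k}\int(-u)\mu_{u}\leq\eta^{2}T+C.
\end{equation}

Take $h$ from Lemma 5. We claim that
\begin{equation}\label{zlow}
\frac{1}{N}\log Z(v)\geq\beta(1-\epsilon-3\eta^{2})T-H(u)-C.
\end{equation}
If $\sup u_{h}\geq T$ this follows at once from (\ref{sup}), because $v\leq C$ and $H\geq0$. Otherwise part (a) of the condition gives $E(u_{h})\geq-\epsilon T-C$. Since $1-\theta^{2}\leq2k_{0}/k$, the inequalities (\ref{conc}) and (\ref{near}) give
\begin{align*}
\int(u_{h}-\theta^{2}v)\mu_{u}&=\int(u_{h}-u)\mu_{u}+(1-\theta^{2})\int u\,\mu_{u}-\theta^{2}\int(v-u)\mu_{u}\\
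&\geq(1-\epsilon)T-2\eta^{2}T-\eta^{2}T-C.
\end{align*}
The claim now follows from Lemma 5 and (\ref{jen}), with $\phi=\beta(u_{h}-\theta^{2}v)$.

We have $-E(v)\leq T+C$ by Lemma 3, and $P(v)\leq P(u)+A\eta T+C$ by (\ref{close}) and (\ref{near}). So (\ref{zlow}) gives
$$F(v)\leq M(u)+(\beta\epsilon+3\beta\eta^{2}+A\eta)T+C.$$
On the other hand $\sup v=O(1)$, so by (\ref{sup}) we have $v=u_{g}+O(1)$ for some $g$ with $\|g\|=1$. Part (b) of the condition and (\ref{near}) give
$$F(v)\geq-2\delta E(v)-C\geq2\delta(1-\eta^{2})T-C.$$
Recall that $\beta\epsilon=\delta/2$. The last two inequalities yield (\ref{coer}) as soon as $(3\beta+2\delta)\eta^{2}+A\eta\leq\delta/2$. This holds for all large $k$, independently of $s$.

\section{Regularity theory: proof of Proposition 4}

The argument is standard. It is close to that in Section 4 of \cite{D}, except that here the $C^{0}$ bound comes from the energy.

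Let $s_{i}\in S^{*}\cap U$ converge to $s\in U$, and let $\omega_{i}=\omega+dd^{c}u_{i}$ be the cscK metrics, with $u_{i}$ normalised. In a local smooth trivialisation of the family the complex structures and the reference metrics converge smoothly. Since $M(u_{i})\leq M(0)\leq C$, the inequalities (\ref{coer}) and (\ref{ord}) give $\int(-u_{i})\mu_{u_{i}}\leq C$.

Let $\Delta_{i}=\tr_{\omega_{i}}dd^{c}$. Bounds on Ricci curvature and diameter, with fixed volume, give a uniform lower bound for the Green's function (\cite{BM}, Section 3). Hence, for any smooth $\phi$,
\begin{equation}\label{green}
\Delta_{i}\phi\geq-1\ \Longrightarrow\ \sup\phi\leq\int\phi\,\mu_{u_{i}}+C.
\end{equation}
As $\Delta_{i}(-u_{i})=\tr_{\omega_{i}}\omega-n\geq-n$, we obtain $|u_{i}|\leq C$.

With the Ricci curvature of $\omega_{i}$ bounded below, the Chern-Lu inequality (see \cite{JMR}) reads $\Delta_{i}\log\tr_{\omega_{i}}\omega\geq-C-C\,\tr_{\omega_{i}}\omega$. The maximum principle, applied to $\log\tr_{\omega_{i}}\omega-(C+1)u_{i}$, now bounds $\tr_{\omega_{i}}\omega$. Define $f_{i}$ by the first of the following equations. The second is then the cscK equation:
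\begin{equation}\label{sys}
\omega_{i}^{n}=e^{f_{i}}\omega^{n},\qquad\Delta_{i}f_{i}=\tr_{\omega_{i}}\Ric(\omega)-\kappa.
\end{equation}
So $\Delta_{i}f_{i}$ is bounded, and (\ref{green}), applied to small multiples of $\pm f_{i}$, bounds the oscillation of $f_{i}$. Since $f_{i}$ vanishes somewhere, it is bounded. Together with the bound on $\tr_{\omega_{i}}\omega$ this gives $C^{-1}\omega\leq\omega_{i}\leq C\omega$.

Now $dd^{c}f_{i}=\Ric(\omega)-\Ric(\omega_{i})$ is bounded, so $f_{i}$ is bounded in $C^{1,\alpha}$. For the complex Monge-Amp\`ere equation, a Laplacian bound and a positive H\"older right side give a $C^{2,\alpha}$ bound, for some $\alpha>0$ \cite{W}. Schauder estimates, applied alternately to the two equations (\ref{sys}), then bound all derivatives of $u_{i}$. A subsequence converges to a cscK potential on $X_{s}$, so $s\in S^{*}$.

\section{Algebraic geometry}

\subsection{Resultants}

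On the potentials $u_{g}$ the energies are logarithms of norms of polynomials. This is well known from the work of S. Zhang \cite{SZ} and Paul \cite{Pa}, and we recall the argument.

Let $Q(\xi_{0},\dots,\xi_{n})$ be the Chow form of $X$. It is the polynomial in $n+1$ row vectors which vanishes exactly when the sections $\xi_{i}\sigma$ have a common zero. Let $Q_{\pm}(\zeta,\xi_{1},\dots,\xi_{n})$ be the analogous resultant for a section $\zeta$ of $L_{\pm}$ and $n$ sections of $L^{k}$ (see \cite{GKZ}, Chapter 3). For any matrix $g$, write $Q\circ g$ and $Q_{\pm}\circ g$ for the result of replacing each $\xi_{i}$ by $\xi_{i}g$. The norm of a polynomial will mean the norm of its vector of coefficients.

\begin{lem} After shrinking $S_{k}$, we can take $Q$ and $Q_{\pm}$ to have coefficients which are regular functions on $S_{k}$ without common zeros. For $g\in GL(N,\bC)$,
$$(n+1)k^{n+1}V\,E(u_{g})=\log\|Q\circ g\|^{2}+O(1),$$
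$$k^{n}V\,E_{\omega_{\pm}}(u_{g})=\log\|Q_{\pm}\circ g\|^{2}+O(1).$$
\end{lem}

For the first statement, form the resultants over the function field of $S$ and spread them out. For a non-zero polynomial of bounded degree, the Gaussian average of $\log|\cdot|^{2}$ differs from $\log\|\cdot\|^{2}$ by a bounded amount, so we may work with the average.

Fix general values of all the arguments but one. Their common zeros are finitely many points $x_{l}$, and the resultant is a constant multiple of the product of the values of the remaining section at the $x_{l}$. The Gaussian average of $\log|\xi g\sigma(x)|^{2}$ over $\xi$ is $ku_{g}(x)$ plus a constant. So inserting $g$ in the remaining argument changes the average by the mean of $k\sum_{l}(u_{g}-u_{I})(x_{l})$, where $I$ is the identity matrix. By Crofton's formula this mean is the integral of $k(u_{g}-u_{I})$ against the product of the Fubini-Study forms of the other arguments. Each of these forms is $k\omega_{u_{g}}$, $k\omega_{u_{I}}$ or $\omega_{\pm}$. Inserting $g$ in one argument after another, the total change for $Q$ is
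$$k^{n+1}\sum_{j=0}^{n}\int(u_{g}-u_{I})\,\omega_{u_{g}}^{j}\wedge\omega_{u_{I}}^{n-j}=(n+1)k^{n+1}V\,(E(u_{g})-E(u_{I})).$$
In the same way, the total change for $Q_{\pm}$ is $k^{n}V(E_{\omega_{\pm}}(u_{g})-E_{\omega_{\pm}}(u_{I}))$. This proves the lemma.

For an invertible $g$ with $\|g\|=1$ put $r(g)=\min_{X}|g\sigma|/|\sigma|\in(0,1]$. We claim that
\begin{equation}\label{r}
\log r(g)^{2}\geq(n+1)k^{n+1}V\,E(u_{g})-C.
\end{equation}
Let the minimum be attained at $x$, and let $z\in\bC^{N}$ be a unit vector representing $\sigma(x)$. The matrix $g'=g-gzz^{*}$ has $\|g-g'\|=r(g)$ and $g'z=0$. All the sections $\xi g'\sigma$ vanish at $x$, so $Q\circ g'=0$. Since $Q\circ g$ is a polynomial in $g$, it follows that $\|Q\circ g\|\leq Cr(g)$. Now (\ref{r}) follows from Lemma 6.

\subsection{Proof of Proposition 2}

We use the following familiar consequence of resolution of singularities (compare \cite{DK}).

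\begin{lem} Let $\cY\rightarrow S_{k}$ be a smooth projective morphism with connected fibres, equipped with a smooth family of volume forms. Let $\phi_{1},\dots,\phi_{l}$ be non-zero algebraic sections of Hermitian vector bundles on $\cY$. Then there is a non-empty Zariski-open set $U\subset S_{k}$ such that the following holds for any real $c_{j}$. If $\Phi=\prod|\phi_{j}|^{c_{j}}$ is bounded (respectively, integrable) on one fibre over $U$, then its fibrewise supremum (respectively, integral) is locally bounded on $U$.
\end{lem}

Take a log resolution $\cY'\rightarrow\cY$ of the ideals defined by the $\phi_{j}$. Let $B_{i}$ be the components of the simple normal crossing divisor formed by their zeros and the exceptional set. By generic smoothness there is a $U$ over which $\cY'$ and all intersections of the $B_{i}$ are smooth. Discard those $B_{i}$ which have no points over $U$. Each remaining one is smooth and proper over $U$, so it meets every fibre. Locally on $\cY'$ there are fibre coordinates $z_{i}$ in which the $B_{i}$ are coordinate hyperplanes. Then $\Phi$, and also the pull-back of the density $\Phi\,d{\rm vol}$, each have the form $\prod|z_{i}|^{2e_{i}}$ times a positive continuous function, where $e_{i}$ depends only on $B_{i}$. Boundedness on one fibre forces all $e_{i}\geq0$ in the first case, and integrability on one fibre forces all $e_{i}>-1$ in the second. The conclusion follows because $\cY'$ is proper over $U$.

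Let $\bP$ be the projective space of $N\times N$ matrices, with its Fubini-Study volume form, and represent its points by matrices with $\|g\|=1$. Apply Lemma 7 to $S_{k}\times\bP$ and the sections $\det g$ and $Q\circ g$, obtaining a set $U_{k,0}$. For $m\geq1$, apply it to the family with fibres $\bP\times(X_{s}^{N})^{m}$ and the following sections:
\begin{itemize}
\item $Q\circ g$, $Q_{+}\circ g$ and $Q_{-}\circ g$;
\item $\det(\sigma_{i}(x_{j}))$, for each of the $m$ factors $X_{s}^{N}$;
\item $g\sigma(x)$, for each of the $mN$ factors $X_{s}$.
\end{itemize}
This gives a set $U_{k,m}$. The $S_{k}$ and the $U_{k,m}$ form the countable collection in Proposition 2. Suppose that $s_{0}$ lies in all of them and satisfies Condition $(\epsilon,3\delta)$.

Put $h=(\det g)^{-1/N}g$. By (\ref{sup}), part (a) of the condition is equivalent to
$$\frac{1+\epsilon}{kN}\log|\det g|^{2}-E(u_{g})\leq C\qquad(\|g\|=1).$$
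By Lemma 6 this says that a product of powers of $|\det g|$ and $\|Q\circ g\|$ is bounded. So (a) holds over $U_{k,0}$.

For (b), put $f(g)=-F(u_{g})-3\delta E(u_{g})$ and choose $m\geq N(n+1)k^{n+1}V/\delta$. We have
$$e^{mNf(g)}=Z(u_{g})^{m}\exp\big(mN((\beta-3\delta)E(u_{g})-P(u_{g}))\big).$$
Write $Z(u_{g})^{m}$ as one integral over $(X^{N})^{m}$, and recall that $P=\frac{1}{2}(E_{\omega_{+}}-E_{\omega_{-}})+\kappa E$. By Lemma 6, the integral of $e^{mNf}$ over $\bP$ is then, up to a factor $e^{O(1)}$, the integral over $\bP\times(X^{N})^{m}$ of a product of real powers of the norms of the sections listed above. At $s_{0}$ the function $f$ is bounded above, so this integral is finite. By Lemma 7,
$$\int_{\bP}e^{mNf}\leq C\qquad\mbox{over }U_{k,m}.$$

It remains to recover a pointwise bound. If $\|g'-g\|\leq r(g)/2$ then $|g'\sigma|/|g\sigma|$ and $\|g'\|$ lie between $1/2$ and $3/2$. So, when $g'$ is invertible, the value of $f$ at the corresponding point of $\bP$ is $f(g)+O(1)$. These points fill a set of volume at least $C^{-1}r(g)^{2N^{2}}$. Hence $e^{mNf(g)}r(g)^{2N^{2}}\leq C$. By (\ref{r}), the choice of $m$ and the bound $E(u_{g})\leq C$,
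$$f(g)\leq-\frac{N}{m}\log r(g)^{2}+C\leq-\delta E(u_{g})+C.$$
That is, $F(u_{g})\geq-2\delta E(u_{g})-C$. So the neighbourhood $U_{k,0}\cap U_{k,m}$ of $s_{0}$ satisfies Condition $(\epsilon,2\delta)$, and Proposition 2 is proved.

\end{document}
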